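\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eqdef}{\overset{\rm def}{=}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Anomalous dissipation for the unforced MHD equations]{Planar Alfv\'en waves and anomalous dissipation for the unforced three-dimensional MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that anomalous dissipation occurs for the three-dimensional incompressible MHD equations with no external force, the viscosity and the resistivity being equal. On the torus we exhibit initial data, independent of the viscosity and H\"older continuous of every order less than one, for which the energy dissipated in any given time interval stays bounded from below as the viscosity goes to zero. The frequencies of these data lie in a plane. A slow modulation in the third direction gives global smooth solutions of finite energy in the whole space which dissipate a fixed fraction of their energy.
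\end{abstract}

\keywords{Magnetohydrodynamics, anomalous dissipation, anisotropy.}

\maketitle

\section{Introduction}

This article is concerned with smooth solutions of a viscous incompressible system which keep dissipating energy when the viscosity tends to zero, although no force acts on them. The system is that of magnetohydrodynamics, on~$\T^3=(\R/2\pi\Z)^3$ or on~$\R^3$:
\[
{\rm(MHD_\nu)}\ \left\{
\begin{array}{l}
\partial_t u+u\cdot\nabla u-b\cdot\nabla b-\nu\Delta u=-\nabla p\\
\partial_t b+u\cdot\nabla b-b\cdot\nabla u-\nu\Delta b=0\\
\dive u=\dive b=0\\
(u,b)_{|t=0}=(u_0,b_0).
\end{array}\right.
\]
Points are written~$x=(x_h,x_3)$ with~$x_h=(x_1,x_2)$. The energy, and the amount of it which a smooth solution loses during a time interval~$I$, are
\[
E(t)\eqdef\frac12\int\big(|u|^2+|b|^2\big)\,dx\quad\hbox{and}\quad
D_\nu(I)\eqdef\nu\int_I\int\big(|\nabla u|^2+|\nabla b|^2\big)\,dx\,dt .
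\]
The zeroth law of turbulence asserts that~$D_\nu(I)$ need not tend to zero with~$\nu$. This is called anomalous dissipation. For freely decaying MHD flows it is observed numerically, see for instance~\cite{mp}. The mathematical problem is to find one initial datum for which it happens.

We begin with what is known. For the Navier--Stokes equations, that is for~$b=0$, I.-J.~Jeong and T.~Yoneda~\cite{jy} obtained anomalous dissipation for families of data depending on~$\nu$. E.~Bru\`e and C.~De~Lellis~\cite{bdl} obtained it for fixed data, with the help of an external force which creates the small scales; see also~\cite{bccds,ch,js}. These works use flows independent of~$x_3$, whose third component is a passive scalar. For a scalar carried by a \emph{prescribed} velocity there are now many examples, starting with~\cite{deij} and including~\cite{av,bsw,ccs,el}. The force has recently been removed from the examples of non-uniqueness of Leray solutions~\cite{hwy,hqsz}, but these concern a fixed viscosity.

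For MHD, the expected picture goes back to J.~B.~Taylor~\cite{taylor}: in the ideal limit the energy decays, while the magnetic helicity is conserved. D.~Faraco and S.~Lindberg~\cite{fl} proved the second half of this statement for weak limits of Leray--Hopf solutions. Convex integration gives weak solutions of the ideal system which do not conserve the energy~\cite{bbv,fls}, but it does not say whether they are such limits. In the opposite direction, small, smooth and localized perturbations of a constant magnetic field in~$\R^3$ stay smooth uniformly in~$\nu$~\cite{bss,cl,hxy}, and show no anomaly. We know of no earlier example of anomalous dissipation for Leray--Hopf solutions of~(MHD$_\nu$) with a fixed datum and no force.

Our main result provides such examples. A function on~$\R^2$ which is supported in the unit disc is identified with a function on~$\T^2$.

\begin{thm}\label{torus}
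There is a divergence free vector field~$V$ on~$\R^2$, supported in the unit disc and belonging to~$C^\alpha$ for all~$\alpha<1$, with the following property. Let~$B$ be a real number, let~$\theta_0$ be any function in~$C^1(\T^2)$ such that~$\nabla\theta_0(0)\neq0$, and set
\[
u_0(x)\eqdef\tfrac12\big(V(x_h),\theta_0(x_h)\big),\qquad
b_0(x)\eqdef\tfrac12\big(V(x_h),-\theta_0(x_h)\big)+Be_3 .
\]
For each~$\nu>0$, the system~{\rm(MHD$_\nu$)} on~$\T^3$ has a unique Leray--Hopf solution. It is smooth for~$t>0$ and bounded uniformly in~$(\nu,t,x)$, and for all~$0\le T_1<T_2$,
\[
\liminf_{\nu\to0}D_\nu\big([T_1,T_2]\big)>0 .
\]
Given~$\alpha<1$, the field~$V$ may be chosen arbitrarily small in~$C^\alpha$.
\end{thm}

One may take for instance~$\theta_0=\sin x_1$. The lower bound holds for all small viscosities and not only along a sequence. The range of H\"older exponents is optimal: if~$V$ is Lipschitz, data of this form give~$D_\nu([0,T])=O(\nu)$, see Remark~\ref{lip}.

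As a consequence, both halves of Taylor's picture are realized by actual ideal limits.

\begin{thm}\label{ideal}
Consider the solutions of Theorem~{\rm\ref{torus}}. Every sequence of viscosities tending to zero has a subsequence along which they converge, weakly in~$L^2$ at each time, to a bounded weak solution~$(u,b)$ of~{\rm(MHD$_0$)}. Any such limit satisfies, for all~$t>0$,
\[
E(0)-E(t)=\int u(t)\cdot b(t)\,dx-\int u_0\cdot b_0\,dx>0 .
\]
If~$b_0$ has zero mean, its magnetic helicity is conserved, and~$\theta_0$ can be chosen so that this helicity is not zero.
\end{thm}

The method for our next result comes from the theory of large global solutions of the Navier--Stokes equations. J.-Y.~Chemin, I.~Gallagher and C.~Mullaert~\cite{cgm}, following~\cite{cg}, consider data whose vertical frequencies are much smaller than the horizontal ones. They write the solution as the sum of a planar flow, of the solution of a linear transport-diffusion equation driven by that flow, and of a small remainder. They use the linear equation to propagate regularity; we shall use it to dissipate energy. The same decomposition carries our examples to the whole space.

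\begin{thm}\label{space}
Let~$V$ be as in Theorem~{\rm\ref{torus}}, and let~$g\in C^\infty_c(\R^2)$ satisfy~$\nabla\partial_1g(0)\ne0$. Let~$\chi\not\equiv0$ and~$\widetilde\chi$ be in~$C^\infty_c(\R)$, with~$\widetilde\chi=1$ near the support of~$\chi$. Define initial data on~$\R^3$ by
\begin{align*}
u_0+b_0&=\widetilde\chi(\e x_3)\big(V(x_h),0\big),\\
u_0-b_0&=\big(-\e\chi'(\e x_3)g(x_h),\,0,\,\chi(\e x_3)\partial_1g(x_h)\big).
\end{align*}
For each~$\nu>0$ there is~$\e_0(\nu)>0$ such that for~$\e\le\e_0(\nu)$, these data generate a global solution of~{\rm(MHD$_\nu$)} which has finite energy and is smooth for~$t>0$. For all~$0\le T_1<T_2$,
\[
\liminf_{\nu\to0}\ \lim_{\e\to0}\ \frac{D_\nu([T_1,T_2])}{E(0)}>0 .
\]
\end{thm}

The scope of these results should be kept in mind. The equality of the viscosity and the resistivity is used in an essential way, and nothing is claimed when~$b=0$. In Theorem~\ref{space}, unlike in Theorem~\ref{torus}, the data depend on~$\nu$ through the constraint on~$\e$.

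We now describe the mechanism. The planar flow is a pure Alfv\'en wave, meaning that its velocity and its magnetic field coincide. It is classical~\cite{els} that such a wave may have any shape~$V$, and that it evolves by the heat equation. We take for~$V$ a superposition of networks, each of which resembles the circulation of blood in a tissue. A tree of arteries distributes a unit flux uniformly over a square, and an interlaced tree of veins collects it. The two trees meet only at infinitely small scales, apart from a small leak. Most of the fluid must therefore pass through a region where the velocity is~$O(\sqrt\nu)$. In such a region a scalar cannot change without being dissipated.

The closest earlier work is that of C.~Johansson and M.~Sorella~\cite{js}. They construct an autonomous planar field in~$C^\alpha$, for any given~$\alpha<1$, which dissipates a passive scalar anomalously. Their proof is probabilistic, and they apply it to the forced Navier--Stokes equations. The underlying idea, a planar flow whose streamlines cross a stagnant set of positive measure, is due to G.~Alberti, S.~Bianchini and G.~Crippa~\cite{abc}, and is related to H.~Whitney's example~\cite{whitney}. We cannot apply~\cite{js}, because without a force the wave diffuses at the same rate as the scalar, and so loses the very scales at which dissipation takes place. Our argument uses only a balance of fluxes, and this balance survives the smoothing. Branching flows also appear in the study of optimal heat transport~\cite{td}, and the damping of waves by an inhomogeneous magnetic field is known in physics as phase mixing~\cite{hp}.

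Here is the plan of the article. In Section~\ref{prelim} we reduce the problem to a planar transport-diffusion equation, state a lower bound for it, and deduce Theorems~\ref{torus} and~\ref{ideal}. Theorem~\ref{space} is proved in Section~\ref{spaceproof}, by means of an approximate solution. The field~$V$ is constructed in Section~\ref{wave}. The last section, which is the heart of the paper, contains the estimate on the transport-diffusion equation.

\section{Preliminaries: notation and Els\"asser variables}\label{prelim}

We write~$X\lesssim Y$ for~$X\le CY$, and~$B(x,r)$ for a disc in the plane. In the variables~$z^\pm\eqdef u\pm b$ the system becomes
\begin{equation}\label{els}
\partial_tz^\pm+z^\mp\cdot\nabla z^\pm-\nu\Delta z^\pm=-\nabla p,\qquad\dive z^\pm=0 .
\end{equation}
With~$z=(z^+,z^-)$, we have~$E=\frac14\|z\|_{L^2}^2$ and~$D_\nu(I)=\frac\nu2\int_I\|\nabla z\|^2_{L^2}\,dt$.

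Let~$V$ be a bounded, H\"older continuous, divergence free vector field on~$\R^2$. We set~$V_\nu(t)\eqdef e^{\nu t\Delta}V$. As~$\nu\to0$, this field converges to~$V$ uniformly on~$[0,T]\times\R^2$ for each~$T$. Given a bounded Lipschitz function~$\theta_0$, we denote by~$\theta_\nu$ the bounded solution of
\[
{\rm(T_\nu)}\ \left\{
\begin{array}{l}
\partial_t\theta_\nu+V_\nu\cdot\nabla\theta_\nu-\nu\Delta\theta_\nu=0\quad\hbox{in}\quad\R^+\times\R^2\\
\theta_{\nu|t=0}=\theta_0 .
\end{array}\right.
\]
It is smooth for~$t>0$ and obeys the maximum principle. The three theorems rest on the next statement, whose proof occupies Sections~\ref{wave} and~\ref{lower}.

\begin{prop}\label{planar}
There is a divergence free vector field~$V$, supported in the unit disc and belonging to~$C^\alpha$ for all~$\alpha<1$, such that the following holds, both for~$V$ and for its~$2\pi$-periodic extension. If~$\theta_0$ is bounded, Lipschitz and of class~$C^1$, with~$\nabla\theta_0(0)\neq0$, then for all~$0\le T_1<T_2$,
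\[
\liminf_{\nu\to0}\ \nu\int_{T_1}^{T_2}\int_{B(0,1)}|\nabla\theta_\nu|^2\,dx\,dt>0 .
\]
Given~$\alpha<1$, the field~$V$ may be chosen arbitrarily small in~$C^\alpha$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{torus}]
The vector fields
\[
z^+\eqdef(V_\nu,B)\quad\hbox{and}\quad z^-\eqdef(0,0,\theta_\nu-B)
\]
do not depend on~$x_3$, are divergence free, and take the required initial values. Since
\[
z^-\cdot\nabla z^+=0\quad\hbox{and}\quad z^+\cdot\nabla z^-=(V_\nu\cdot\nabla\theta_\nu)\,e_3,
\]
they solve~\eqref{els} with~$p=0$. They are uniformly bounded by the maximum principle. By weak-strong uniqueness, there is no other Leray--Hopf solution. Finally
\[
D_\nu(I)=\pi\nu\int_I\int_{\T^2}\big(|\nabla V_\nu|^2+|\nabla\theta_\nu|^2\big)\,dx_h\,dt ,
\]
and Proposition~\ref{planar} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ideal}]
For~$\nu\le1$, the family~$\theta_\nu$ is bounded in~$L^\infty$ and~$\partial_t\theta_\nu$ is bounded in~$L^\infty(\R^+;H^{-2})$. A subsequence thus converges, weakly in~$L^2$ at each time, to a solution of~$\partial_t\theta+\dive(V\theta)=0$. Then~$z^+=(V,B)$ and~$z^-=(0,0,\theta-B)$ solve~\eqref{els} with~$\nu=0$. The energy identity for~$\theta_\nu-B$, weak lower semicontinuity and Proposition~\ref{planar} give~$\|z^-(t)\|_{L^2}<\|z^-(0)\|_{L^2}$ for~$t>0$. As~$E+\int u\cdot b\,dx=\frac12\|z^+\|_{L^2}^2$ is constant, the first assertion follows.

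Write~$V=(\partial_2\psi,-\partial_1\psi)$, where~$\psi\in C^1(\T^2)$ has zero mean. If~$b$ has zero mean, its helicity is
\[
\int b\cdot{\rm curl}^{-1}b\,dx=-\frac12\int\psi\,\theta\,dx .
\]
It is constant because~$V\cdot\nabla\psi=0$, and it is not zero as soon as~$\theta_0$ is not orthogonal to~$\psi$.
\end{proof}

\begin{rmk}\label{lip}
{\rm If~$V$ is Lipschitz, then~$\|\nabla V_\nu\|_{L^\infty}\le\|\nabla V\|_{L^\infty}$, and the maximum principle gives~$\|\nabla\theta_\nu(t)\|_{L^\infty}\le e^{t\|\nabla V\|_{L^\infty}}\|\nabla\theta_0\|_{L^\infty}$. Hence~$D_\nu([0,T])=O(\nu)$.}
\end{rmk}

\section{Proof of Theorem~\ref{space}}\label{spaceproof}

In this section~$\nu$ is fixed. Constants may depend on it, but not on~$\e\in\,]0,1/2[$.

\subsection{The approximate solution and the conclusion of the proof}
Let~$\theta_\nu$ solve~(T$_\nu$) with the compactly supported field~$V$ and with~$\theta_0=\partial_1g$. Let~$G$ be the planar vector field defined by
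\[
\partial_tG-\nu\Delta G=-V_\nu\theta_\nu,\qquad G_{|t=0}=(g,0).
\]
The functions~$\dive G$ and~$\theta_\nu$ solve the same forced heat equation with the same datum, so they are equal. The vector fields
\[
Z^+\eqdef\widetilde\chi(\e x_3)(V_\nu,0)\quad\hbox{and}\quad Z^-\eqdef\big(-\e\chi'(\e x_3)G,\ \chi(\e x_3)\theta_\nu\big)
\]
are therefore divergence free, and their initial values are~$u_0\pm b_0$. The following two lemmas are proved in Paragraphs~\ref{parapp} and~\ref{parerr}.

\begin{lemma}\label{app}
The functions~$V_\nu$, $\theta_\nu$ and~$G$ are bounded, and they belong to the space~$L^2(\R^+;W^{1,\infty}(\R^2))$. The functions~$V_\nu$, $\nabla V_\nu$, $\theta_\nu$ and~$\nabla G$ belong to~$L^2(\R^+\times\R^2)$. Moreover~$\|G(t)\|^2_{L^2}\lesssim(1+t)^{-1}$.
\end{lemma}

\begin{lemma}\label{err}
We have~$\partial_tZ^\pm+Z^\mp\cdot\nabla Z^\pm-\nu\Delta Z^\pm=F^\pm-\nu\partial_3^2Z^\pm$, where
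\[
\Big(\int_0^\infty\|F\|_{L^2}\,dt\Big)^2+\int_0^{\e^{-3}}\big(\|F\|^2_{L^2}+\|\partial_3Z\|^2_{L^2}+\|\partial_3^2Z\|^2_{L^2}\big)\,dt\lesssim\e .
\]
\end{lemma}

We look for a solution~$z=Z+R$. The remainder vanishes at~$t=0$, is divergence free, and solves
\[
\partial_tR^\pm+(Z^\mp+R^\mp)\cdot\nabla R^\pm+R^\mp\cdot\nabla Z^\pm-\nu\Delta R^\pm=-F^\pm+\nu\partial_3^2Z^\pm-\nabla p .
\]
This system has a local solution in~$H^1$, which persists as long as~$X\eqdef\|R\|_{H^1}^2$ is bounded. We add the energy estimates in~$L^2$ and in~$\dot H^1$. In the first one, the terms~$R^\mp\cdot\nabla Z^\pm$ and~$\partial_3^2Z^\pm$ are integrated by parts. This gives
\begin{align*}
X'+\nu\|\nabla R\|^2_{H^1}\lesssim{}&\|Z\|^2_{W^{1,\infty}}X+X^2\|\nabla R\|^2_{L^2}+\|F\|_{L^2}X^{\frac12}\\
&+\|F\|_{L^2}^2+\|\partial_3Z\|^2_{L^2}+\|\partial_3^2Z\|^2_{L^2}.
\end{align*}
While~$X$ is small, the second term on the right is absorbed by the left-hand side. By the two lemmas, Gronwall's inequality and a continuity argument, if~$\e$ is small then~$R$ exists on~$[0,\e^{-3}]$ and~$X\lesssim\e$ there.

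Next,~$\|z(0)\|^2_{L^2}\lesssim\e^{-1}$. The energy identity thus provides a time in~$]0,\e^{-3}[$ at which~$\|z\|^2_{L^2}\|\nabla z\|^2_{L^2}\lesssim\e$. From that time on, Leray's inequality
\[
\frac d{dt}\|\nabla z\|_{L^2}^2+2\nu\|\Delta z\|^2_{L^2}\lesssim\big(\|z\|_{L^2}\|\nabla z\|_{L^2}\big)^{\frac12}\|\Delta z\|^2_{L^2}
\]
shows that~$\|\nabla z\|_{L^2}$ does not increase. The solution is therefore global, and smooth for~$t>0$. Finally, as~$\e\to0$, we have for any bounded interval~$I$
\begin{align*}
\e D_\nu(I)&\longrightarrow\frac\nu2\int_I\big(\|\widetilde\chi\|^2_{L^2}\|\nabla V_\nu\|^2_{L^2}+\|\chi\|^2_{L^2}\|\nabla\theta_\nu\|^2_{L^2}\big)\,dt,\\
\e E(0)&\longrightarrow\frac14\big(\|\widetilde\chi\|^2_{L^2}\|V\|^2_{L^2}+\|\chi\|^2_{L^2}\|\partial_1g\|^2_{L^2}\big).
\end{align*}
Theorem~\ref{space} now follows from Proposition~\ref{planar}. \qed

\subsection{Bounds on the profiles (Lemma~\ref{app})}\label{parapp}
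The field~$V$ is compactly supported, has zero mean and belongs to~$C^{1/2}$. Hence
\begin{gather*}
\|V_\nu(t)\|_{L^\infty}\lesssim(1+t)^{-\frac32},\qquad\|V_\nu(t)\|_{L^2}\lesssim(1+t)^{-1},\\
\|\nabla V_\nu(t)\|_{L^\infty}\lesssim\min\big(t^{-\frac14},t^{-2}\big),
\end{gather*}
and~$\nabla V_\nu$ is in~$L^2(\R^+\times\R^2)$ by the energy identity. As the drift is divergence free, we have~$\|\theta_\nu(t)\|_{L^1}\le\|\theta_0\|_{L^1}$, as well as Nash's bound~$\|\theta_\nu(t)\|_{L^\infty}\le C(\nu t)^{-1}\|\theta_0\|_{L^1}$, see~\cite{nash}. It follows that
\[
\|V_\nu\theta_\nu(t)\|_{L^1}\lesssim(1+t)^{-\frac32}\quad\hbox{and}\quad\|V_\nu\theta_\nu(t)\|_{L^\infty}\lesssim(1+t)^{-\frac52}.
\]
Duhamel's formula, split at time~$t/2$, gives~$\|G(t)\|_{L^1}\lesssim1$ and~$\|G(t)\|_{L^\infty}\lesssim(1+t)^{-1}$, whence the bound on~$\|G(t)\|_{L^2}$. Since~$V_\nu\theta_\nu$ is in~$L^1(\R^+;L^2)$, the energy estimate puts~$\nabla G$, and so~$\theta_\nu$, in~$L^2(\R^+\times\R^2)$. Lastly, the drift is bounded and the data are smooth, so Duhamel's formula on time intervals of a fixed small length gives
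\[
\|\nabla\theta_\nu(t)\|_{L^\infty}+\|\nabla G(t)\|_{L^\infty}\lesssim(1+t)^{-1}.
\]
The lemma is proved. \qed

\subsection{Bounds on the error (Lemma~\ref{err})}\label{parerr}
Since~$\widetilde\chi=1$ near the support of~$\chi$, a direct computation gives
\[
F^+=-\e\chi'(\e x_3)\big(G\cdot\nabla V_\nu,0\big),\qquad F^-=\e\chi'(\e x_3)\big(V_\nu\theta_\nu-V_\nu\cdot\nabla G,0\big).
\]
In each of the three products, one factor is in~$(L^2\cap L^\infty)(\R^+;L^\infty)$ and the other is in~$L^2(\R^+;L^2)$. The norm of~$\e\chi'(\e\,\cdot)$ in~$L^2(\R)$ is of order~$\e^{1/2}$, which gives the bounds on~$F$. Moreover
\[
\|\partial_3Z\|^2_{L^2}+\|\partial_3^2Z\|^2_{L^2}\lesssim\e\big(\|V_\nu\|^2_{L^2}+\|\theta_\nu\|^2_{L^2}\big)+\e^3\|G\|^2_{L^2},
\]
and the integral of the right-hand side over~$[0,\e^{-3}]$ is~$O(\e+\e^3|\log\e|)$. \qed

\section{Construction of the planar wave}\label{wave}

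From now on everything takes place in~$\R^2$. The construction involves a number~$\eta\in\,]0,10^{-3}]$, the relative width of the channels, which is given a universal value in Paragraph~\ref{coarse}. The constants denoted by~$C$ or implied by~$\lesssim$ are universal, and in particular independent of~$\eta$.

\subsection{Two interlaced trees}
Set~$\ell_k\eqdef3^{-k}$. Let~$\cQ_k$ be the family of the~$9^k$ closed squares of side~$\ell_k$ which tile~$Q\eqdef[0,1]^2$. A line~$\{x_i=p\ell_k\}$, with~$p\in\Z$, is called an even or an odd line of generation~$k$, according to the parity of~$p$. It keeps its parity in all later generations.

Each~$S\in\cQ_k$ has one corner~$a(S)$ which lies on two even lines. The opposite corner~$v(S)$ lies on two odd lines. (These are the corners through which Peano's curve enters and leaves~$S$, in some order.) Let~$\Phi_S$ be the affine map with diagonal linear part which sends~$(0,0)$ to~$a(S)$ and~$(3,3)$ to~$v(S)$. In the square~$[0,3]^2$ consider the two disjoint arcs
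\[
T^a\eqdef\big([0,2]\times\{0\}\big)\cup\big(\{0,2\}\times[0,2]\big),\qquad
T^v\eqdef\big([1,3]\times\{3\}\big)\cup\big(\{1,3\}\times[1,3]\big).
\]
The first contains the four points with even coordinates, and the second the four points with odd coordinates. For~$k\ge1$, the arteries and the veins of generation~$k$ are
\[
\cA_k\eqdef\bigcup_{S\in\cQ_{k-1}}\Phi_S(T^a)\quad\hbox{and}\quad\cV_k\eqdef\bigcup_{S\in\cQ_{k-1}}\Phi_S(T^v).
\]
If~$S\in\cQ_k$ is contained in~$S'\in\cQ_{k-1}$, we denote by~$\gamma^a_S$ the path from~$a(S')$ to~$a(S)$ in~$\Phi_{S'}(T^a)$. Likewise~$\gamma^v_S$ is the path from~$v(S')$ to~$v(S)$ in~$\Phi_{S'}(T^v)$. These paths may be reduced to a point.

To close the circuit, take an integer~$L\ge4$. Let~$\Gamma$ be the polygonal path from~$v(Q)$ to~$a(Q)$ with successive vertices
\[
(1,1),\quad(1,3),\quad(-L,3),\quad(-L,0),\quad(0,0).
\]
We set~$\cA_0\eqdef[-L,0]\times\{0\}$ and~$\cV_0\eqdef\{1\}\times[1,3]$, and~$\cS_k\eqdef\cA_k\cup\cV_k$ for~$k\ge0$.

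\begin{lemma}\label{sep}
If~$0\le m\le k$, then~$\dist(\cA_k,\cV_m)\ge\ell_k$ and~$\dist(\cV_k,\cA_m)\ge\ell_k$.
\end{lemma}

\begin{proof}
These sets are unions of closed edges of the lattice~$\ell_k\Z^2$, so it is enough to check that they are disjoint. This is clear if~$k=0$. Let~$k\ge1$. The set~$\cA_k$ meets no odd line of generation~$k-1$, and~$\cV_k$ meets no even line of that generation. If~$m<k$, then~$\cV_m$ lies on odd lines and~$\cA_m$ on even lines of generation~$k-1$, which settles this case. The same is true of the horizontal segments of~$\cV_k$ and~$\cA_k$. There remain their vertical segments, which lie on lines of generation~$k$ of opposite parities.
\end{proof}

\subsection{The flow in the network}
Fix an even function~$\rho^0\in C^\infty_c(]-\frac12,\frac12[)$ of integral one, with~$0\le\rho^0\le2$ and~$\rho^0=2$ on~$[-\frac18,\frac18]$. Define
\[
\rho_w(x)\eqdef\frac1{w^2}\rho^0\Big(\frac{x_1}w\Big)\rho^0\Big(\frac{x_2}w\Big),\qquad w_k\eqdef\frac{\eta\,\ell_k}{(k+1)^2},
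\]
and, for~$k\geq1$,
\[
K_k(x)\eqdef-\int_{w_k}^{w_{k-1}}x\,\rho_w(x)\,\frac{dw}w .
\]
We have~$w_{k-1}\le12w_k$ and~$\dive K_k=\rho_{w_{k-1}}-\rho_{w_k}$. For a polygonal path~$\gamma$ from~$p$ to~$q$, let~$[\gamma]$ be the length measure on~$\gamma$ multiplied by the unit tangent, so that~$\dive[\gamma]=\delta_p-\delta_q$. We set
\[
\mu^a_k\eqdef\ell_k^2\sum_{S\in\cQ_k}\delta_{a(S)}\quad\hbox{and, for~$k\geq1$,}\quad
W^a_k\eqdef\rho_{w_k}*\Big(\ell_k^2\sum_{S\in\cQ_k}[\gamma^a_S]\Big)+K_k*\mu^a_{k-1}.
\]
Then
\begin{equation}\label{telescope}
\dive W^a_k=\rho_{w_{k-1}}*\mu^a_{k-1}-\rho_{w_k}*\mu^a_k .
\end{equation}
We define~$\mu^v_k$ and~$W_k^v$ in the same way, and finally
\[
W_0\eqdef\rho_{w_0}*[\Gamma],\qquad W_k\eqdef W^a_k-W^v_k\quad(k\ge1),\qquad W\eqdef\sum_{k\ge0}W_k .
\]
The field~$W_k$ is supported within distance~$12w_k$ of~$\cS_k$ if~$k\geq1$, and of~$\Gamma$ if~$k=0$.

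\begin{lemma}\label{field}
The field~$W$ is divergence free and supported in~$B(0,2L)$. For each~$\alpha<1$ it is bounded in~$C^\alpha$ independently of~$L$. For all~$k\ge0$, $x\in\R^2$, $r>0$ and~$s\geq0$,
\begin{equation}\label{mass}
\int_{B(x,r)}|e^{s\Delta}W_k|\,dy\lesssim\ell_k\,r\,(\ell_k+r).
\end{equation}
\end{lemma}

\begin{proof}
Each edge of the lattice~$\ell_k\Z^2$ belongs to a bounded number of the paths of generation~$k$. Hence
\[
\|W_k\|_{L^\infty}\lesssim\frac{\ell_k^2}{w_k}\quad\hbox{and}\quad\|\nabla W_k\|_{L^\infty}\lesssim\frac{\ell_k^2}{w_k^2}.
\]
By interpolation~$\|W_k\|_{C^\alpha}\lesssim\eta^{-2}(k+1)^4\ell_k^{1-\alpha}$, which is summable. By~\eqref{telescope}, the divergence of~$\sum_{k\le n}W_k$ is~$\rho_{w_n}*(\mu^v_n-\mu^a_n)$, and this tends to zero in the sense of distributions.

The~$12w_k$-neighbourhood of the lines of generation~$k$ meets~$B(x,r)$ in a set of area at most~$Cw_kr(1+r/\ell_k)$. This gives~\eqref{mass} for~$s=0$. The bound is uniform in~$x$, so it is preserved by convolution with a probability density.
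\end{proof}

We shall also use the explicit form of~$W$ in the inlet. Set~$\sigma\eqdef2/\eta$ and~$U(x_2)\eqdef\eta^{-1}\rho^0(x_2/\eta)$, so that~$U=\sigma$ on~$[-\eta/8,\eta/8]$. In the half plane~$x_1\le-1$ we have~$W=W_0$, and only the last segment of~$\Gamma$ points to the right. Therefore
\begin{equation}\label{inlet}
W^1\le\sigma\ \hbox{ if }x_1\le-1,\qquad W=U(x_2)e_1\ \hbox{ in }[-L+1,-1]\times[-1,2].
\end{equation}

The following proposition is proved in Section~\ref{lower}.

\begin{prop}\label{key}
There is a value of~$\eta$ for which the following holds. Let~$\tau\ge0$, let~$I\eqdef[\tau,\tau+30]$, and let~$L$ be the least integer such that~$L\ge\sigma(\tau+30)+4$. Let~$V$ and~$\theta_0$ be as in the definition of~{\rm(T$_\nu$)}, and assume that
\[
V=W\quad\hbox{and}\quad|\theta_0(x)-x_1|\le\tfrac14\quad\hbox{in }B(0,3L).
\]
Then
\[
\liminf_{\nu\to0}\ \nu\int_I\int_{B(0,3L)}|\nabla\theta_\nu|^2\,dx\,dt>0 .
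\]
\end{prop}

\subsection{Proof of Proposition~\ref{planar}}
Consider the triples~$(A,\tau,O)$, where~$A\ge1$ and~$\tau\ge0$ are integers and~$O$ is a rotation of rational angle. Choose a sequence~$(A_j,\tau_j,O_j)_{j\ge1}$, with~$A_j\le j$, in which each triple appears infinitely often. Let~$L_j$ and~$W^{(j)}$ be the length and the field associated with~$\tau_j$ in Proposition~\ref{key}. For~$\lambda\in\,]0,1]$, set
\[
y_j\eqdef(2^{-j},0),\qquad r_j\eqdef\frac{\lambda2^{-j}}{12L_j},\qquad
V(x)\eqdef\sum_{j\ge1}A_jr_j\,O_jW^{(j)}\Big(O_j^{-1}\frac{x-y_j}{r_j}\Big).
\]
The discs~$B(y_j,3L_jr_j)$ are disjoint and contained in the unit disc. By Lemma~\ref{field}, the field~$V$ is divergence free, and for all~$\alpha<1$,
\[
\|V\|_{C^\alpha}\le C_\alpha\sum_jj\,r_j^{1-\alpha}\le C'_\alpha\lambda^{1-\alpha}.
\]

Now let~$\theta_0$, $T_1$ and~$T_2$ be given. By linearity we may assume that~$|\nabla\theta_0(0)|=1$. Choose~$A$ and~$\tau$ such that~$[\tau,\tau+30]\subset[AT_1,AT_2]$. This determines~$L$. Then choose~$O$ such that~$|O^{-1}\nabla\theta_0(0)-e_1|\le1/(24L)$. For an index~$j$ corresponding to this triple, the function
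\[
\widetilde\theta(t,y)\eqdef\frac1{r_j}\Big(\theta_\nu\Big(\frac tA,\,y_j+r_jOy\Big)-\theta_0(y_j)\Big)
\]
solves~(T$_{\widetilde\nu}$) with~$\widetilde\nu=\nu/(Ar_j^2)$, for the field~$(Ar_j)^{-1}O^{-1}V(y_j+r_jOy)$. This field equals~$W^{(j)}$ in~$B(0,3L)$, whether or not~$V$ has been extended periodically. As~$\theta_0$ is of class~$C^1$, we can fix~$j$ so large that~$\widetilde\theta(0,y)$ differs from~$y\cdot e_1$ by at most~$1/4$ in~$B(0,3L)$. Proposition~\ref{key} then applies to~$\widetilde\theta$, and the result follows by scaling back. \qed

\section{The lower bound for the transport-diffusion equation}\label{lower}

This section contains the proof of Proposition~\ref{key}.

\subsection{The balance of marked fluid and the conclusion of the proof}
We mark the fluid which is due to reach the square~$Q$ after time~$\tau$. Set~$c\eqdef-\sigma\tau-\frac52$. Let~$\beta:\R\to[0,1]$ be smooth, equal to~$1$ on~$]-\infty,c-\frac14]$ and to~$0$ on~$[c+\frac14,\infty[$. The function~$f_\nu\eqdef\beta(\theta_\nu)$ satisfies
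\begin{equation}\label{marked}
\partial_tf_\nu+V_\nu\cdot\nabla f_\nu-\nu\Delta f_\nu=-q_\nu\quad\hbox{with}\quad q_\nu\eqdef\nu\beta''(\theta_\nu)|\nabla\theta_\nu|^2 .
\end{equation}
We shall work in the rectangle~$\Omega\eqdef[-2,2]\times[-1,2]$, whose area is~$12$, and in its subsets
\[
\Omega'\eqdef[-1,2]^2\quad\hbox{and}\quad P\eqdef\,]-2,-1[\,\times\,]-\eta/8,\eta/8[\,.
\]
We also fix a smooth nondecreasing function~$\kappa$, equal to~$0$ on~$]-\infty,-2]$ and to~$1$ on~$[-1,\infty[$.

The first lemma says that the marked fluid arrives on time. It is proved in Paragraph~\ref{pararrival}.

\begin{lemma}\label{arrival}
As~$\nu\to0$, the function~$f_\nu(\tau)$ tends to~$0$ in~$L^1(\Omega')$, and for each~$t$ in~$[\tau+1,\tau+30]$, the function~$f_\nu(t)$ tends to~$1$ in~$L^1(P)$.
\end{lemma}

The second one provides a cut-off~$\varphi_\nu$ of the arteries and a cut-off~$\zeta_\nu$ of the region where the flow is slow. It says that, up to a bounded leak, the fluid can leave the arteries only through the slow region. It is proved in Paragraph~\ref{partest}.

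\begin{lemma}\label{test}
There is a universal value of~$\eta$ for which the following holds. For~$\nu$ small enough there are Lipschitz functions~$\varphi_\nu$ and~$\zeta_\nu$ from~$\Omega$ to~$[0,1]$ such that, with a constant~$M$ independent of~$\nu$:
\begin{enumerate}
\item $\varphi_\nu=1$ on~$[-2,-1]\times[-\eta,\eta]$, and~$\varphi_\nu$ vanishes near the top, bottom and right sides of~$\Omega$. The support of~$\zeta_\nu$ lies in the interior of~$\Omega'$.
\item $\|\nabla\varphi_\nu\|_{L^\infty}+\|\nabla\zeta_\nu\|_{L^\infty}\le M\nu^{-\frac12}$ and~$\|\zeta_\nu V_\nu\|_{L^2(I\times\Omega)}\le M\nu^{\frac12}$.
\item For any measurable function~$f:I\times\Omega\to[0,1]$,
\[
\int_I\int_\Omega f\,|V_\nu\cdot\nabla\varphi_\nu|\,dx\,dt\le1+M\Big(\int_I\int_\Omega f\,\zeta_\nu\,dx\,dt\Big)^{\frac12}.
\]
\end{enumerate}
\end{lemma}

Let us admit these lemmas, and suppose that the conclusion of Proposition~\ref{key} fails. Then along some sequence~$\nu\to0$,
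\begin{equation}\label{nodiss}
\nu^{\frac12}\|\nabla f_\nu\|_{L^2(I\times\Omega)}+\|q_\nu\|_{L^1(I\times\Omega)}\longrightarrow0 .
\end{equation}

We first show that the marked fluid does not enter the slow region. By~\eqref{marked}, for~$t\in I$,
\[
\int_\Omega f_\nu(t)\zeta_\nu\,dx=\int_\Omega f_\nu(\tau)\zeta_\nu\,dx-\int_\tau^t\int_\Omega\Big((\zeta_\nu V_\nu+\nu\nabla\zeta_\nu)\cdot\nabla f_\nu+q_\nu\zeta_\nu\Big)\,dx\,dt' .
\]
The right-hand side tends to zero uniformly in~$t$, by Lemma~\ref{arrival}, Lemma~\ref{test}\,(2) and~\eqref{nodiss}. Lemma~\ref{test}\,(3) then gives
\begin{equation}\label{outflow}
\limsup_{\nu\to0}\int_I\int_\Omega f_\nu\,|V_\nu\cdot\nabla\varphi_\nu|\,dx\,dt\le1 .
\end{equation}

Next we test~\eqref{marked} against~$\kappa(x_1)\varphi_\nu$, which vanishes on the boundary of~$\Omega$. The terms containing~$\nu\nabla f_\nu$ and~$q_\nu$ tend to zero, again by Lemma~\ref{test}\,(2) and~\eqref{nodiss}. Thus
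\begin{equation}\label{balance}
\Big[\int_\Omega f_\nu\,\kappa\,\varphi_\nu\,dx\Big]_\tau^{\tau+30}=\int_I\int_\Omega f_\nu\,\big(\varphi_\nu\,\kappa'\,V_\nu^1+\kappa\,V_\nu\cdot\nabla\varphi_\nu\big)\,dx\,dt+o(1).
\end{equation}
The left-hand side is at most the area of~$\Omega$. By~\eqref{inlet} and Lemma~\ref{test}\,(1), the function~$\varphi_\nu\kappa'V^1_\nu$ converges uniformly on~$I\times\Omega$ to~$\kappa'(x_1)U(x_2)$. This limit is nonnegative, and its integral over~$P$ is~$\sigma\eta/4=1/2$. By Lemma~\ref{arrival},
\[
\liminf_{\nu\to0}\int_I\int_\Omega f_\nu\,\varphi_\nu\,\kappa'\,V_\nu^1\,dx\,dt\ge\frac{29}2 .
\]
With~\eqref{outflow} and~\eqref{balance} we find~$12\ge\frac{29}2-1$, which is false. Proposition~\ref{key} is proved. \qed

\subsection{Transport in the inlet (Lemma~\ref{arrival})}\label{pararrival}
Let~$h\ge0$ be a convex function. Then~$h(\theta_\nu)$ is a subsolution of~(T$_\nu$), bounded uniformly in~$\nu$. Let~$\Psi\ge0$ be smooth and compactly supported in~$[0,t]\times B(0,3L)$, and assume that
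\[
\partial_t\Psi+W\cdot\nabla\Psi\le0\quad\hbox{and}\quad h(\theta_0)\Psi(0)=0 .
\]
Then, as~$\nu\to0$,
\begin{equation}\label{convex}
\int h(\theta_\nu(t))\Psi(t)\,dx\le\int_0^t\int h(\theta_\nu)\big((V_\nu-W)\cdot\nabla\Psi+\nu\Delta\Psi\big)\,dx\,dt'\longrightarrow0 .
\end{equation}

$\bullet$ Take~$t=\tau$, $h(s)=(c+\frac14-s)_+$ and
\[
\Psi(t',x)=\kappa\big(x_1+\sigma(\tau-t')\big)\,\omega(x),
\]
where~$\omega\in C_c^\infty(B(0,3L))$ is nonnegative and equal to~$1$ on~$B(0,2L)$. We have~$W\cdot\nabla\omega=0$, so~$\partial_t\Psi+W\cdot\nabla\Psi=(W^1-\sigma)\kappa'\omega$. This is nonpositive by~\eqref{inlet}, because~$x_1\le-1$ wherever the factor~$\kappa'$ is not zero. On the support of~$\Psi(0)$ we have~$x_1\ge-\sigma\tau-2$, hence~$\theta_0\ge c+\frac14$. Since~$\beta\le\|\beta'\|_{L^\infty}h$ and~$\Psi(\tau)=1$ on~$\Omega'$, the first assertion follows from~\eqref{convex}.

$\bullet$ Take~$t\in[\tau+1,\tau+30]$, $h(s)=(s-c+\frac14)_+$ and
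\[
\Psi(t',x)=\Psi_0\big(x+\sigma(t-t')e_1\big),
\]
where~$\Psi_0\in C^\infty_c(P)$ is nonnegative. By the choice of~$L$, the support of~$\Psi(t')$ stays in the rectangle~$[-L+2,-1]\times[-\eta/8,\eta/8]$, where~$W=\sigma e_1$. Hence~$\partial_t\Psi+W\cdot\nabla\Psi=0$. On the support of~$\Psi(0)$ we have~$x_1\le-1-\sigma t\le-\sigma\tau-3$, hence~$\theta_0\le c-\frac14$. Since~$0\le1-\beta\le\|\beta'\|_{L^\infty}h$ and~$\Psi_0$ is arbitrary, the second assertion follows. \qed

\subsection{Construction of the test functions (Lemma~\ref{test})}\label{partest}
In this paragraph~$M$ stands for various constants which may depend on~$\eta$, $\tau$ and~$\|V\|_{L^\infty}$, but not on~$\nu$. Let~$n$ be the largest integer such that
\begin{equation}\label{defn}
\nu(\tau+30)\le\eta^4\ell_n^2 .
\end{equation}
Then~$n\to\infty$ as~$\nu\to0$, and~$M^{-1}\nu^{1/2}\le\ell_n\le M\nu^{1/2}$. We write~$W_{k,\nu}(t)\eqdef e^{\nu t\Delta}W_k$. The generations~$k\le n$ are called coarse, and the others fine.

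\subsubsection{The cut-off of the arteries}
For~$0\le k\le n$, define
\[
s_k\eqdef24\,\eta\,\ell_k\Big(\frac1{(k+1)^2}+\frac1{(n-k+1)^2}\Big).
\]
The first term accounts for the width of the channels, and the second for their spreading under the heat flow. These radii satisfy~$24w_k\le s_k\le\ell_k/20$, as well as
\begin{equation}\label{radii}
\sum_{k=0}^n\frac{s_k}{\ell_k}\lesssim\eta,\qquad\frac{\ell_n}{s_k}\le\frac{(n-k+1)^2}{\eta\,3^{n-k}},\qquad s_k\le2s_m\ \hbox{ if }m\le k .
\end{equation}
For the last inequality, note that~$s_k/s_m\le(1+k-m)^23^{m-k}$.

Let~$\chi^a_k$ be a Lipschitz function with values in~$[0,1]$, equal to~$1$ within distance~$2s_k$ of~$\cA_k$ and to~$0$ beyond distance~$3s_k$, with~$|\nabla\chi_k^a|\le1/s_k$. Let~$\chi^v_k$ be associated with~$\cV_k$ in the same way. By Lemma~\ref{sep} these two functions have disjoint supports.

Neighbourhoods of different generations do overlap, and there we give priority to the coarser one. Namely we set
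\[
\phi_{n+1}\eqdef0,\qquad\phi_k\eqdef\chi^a_k+(1-\chi^a_k-\chi^v_k)\,\phi_{k+1}\quad(0\le k\le n),\qquad\varphi_\nu\eqdef\phi_0 .
\]
These functions take values in~$[0,1]$. The function~$\varphi_\nu$ equals~$1$ within distance~$2s_0$ of~$\cA_0$, and it vanishes beyond distance~$1/4$ of~$Q\cup\cA_0$. So it satisfies assertion~(1). Moreover~$\nabla\varphi_\nu=\sum_{m=0}^ng_m$ almost everywhere, with
\[
g_m\eqdef\Big((1-\phi_{m+1})\nabla\chi^a_m-\phi_{m+1}\nabla\chi^v_m\Big)\prod_{i<m}(1-\chi^a_i-\chi^v_i).
\]
The field~$g_m$ is supported within distance~$3s_m$ of~$\cS_m$, and~$|g_m|\le1/s_m$. By~\eqref{radii},
\begin{equation}\label{gradphi}
\|\nabla\varphi_\nu\|_{L^\infty}\le\sum_{m=0}^n\frac1{s_m}\lesssim\frac1{\eta\,\ell_n},
\end{equation}
which is the bound on~$\nabla\varphi_\nu$ in assertion~(2).

Let~$N_k\eqdef\{x\in\Omega\,:\,\dist(x,\cS_k)<2s_k\}$. The essential property of~$\varphi_\nu$ is that
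\begin{equation}\label{vanish}
g_m=0\ \hbox{ a.e. in }N_k,\quad\hbox{unless}\quad m<k\ \hbox{ and }\ \ell_k\le10s_m .
\end{equation}
Indeed, if~$m>k$ the product defining~$g_m$ vanishes in~$N_k$, and if~$m=k$ the two gradients do. Assume now that~$m<k$ and~$\ell_k>10s_m$, and that~$\dist(x,\cA_k)<2s_k$. For~$m\le i\le k$, Lemma~\ref{sep} and~\eqref{radii} give
\[
\dist(x,\cV_i)\ge\ell_k-2s_k>6s_m\ge3s_i ,
\]
so that~$\chi^v_i=0$ near~$x$. As~$\phi_k=1$ near~$x$, we find successively~$\phi_k=\dots=\phi_{m+1}=1$ near~$x$, and therefore~$g_m=0$ there. If instead~$\dist(x,\cV_k)<2s_k$, the same argument gives~$\chi^a_m=0$ and~$\phi_{m+1}=0$ near~$x$. This proves~\eqref{vanish}.

\subsubsection{The coarse generations}\label{coarse}
We claim that for all~$t\in I$,
\begin{equation}\label{leak}
\sum_{k=0}^n\int_\Omega|W_{k,\nu}(t)|\,|\nabla\varphi_\nu|\,dx\lesssim\eta .
\end{equation}

$\bullet$ We first look away from the channels. Let~$k\le n$, and let~$x\in\Omega$ be such that~$\dist(x,\cS_k)\ge s_k$. Then~$x$ is at distance at least~$s_k/2$ from the support of~$W_k$. (For~$k=0$, observe that~$\Gamma\setminus\cS_0$ is at distance at least~$1$ from~$\Omega$.) The heat kernel at time~$\nu t$ is bounded by~$C(\nu t)^2|y|^{-6}$. Summing~\eqref{mass} over dyadic annuli, and then using~\eqref{defn} and~\eqref{radii}, we obtain
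\begin{equation}\label{tail}
|W_{k,\nu}(t,x)|\lesssim\frac{(\nu t)^2\ell_k^2}{s_k^5}\lesssim\eta^3\ell_n\,\frac{(n-k+1)^{10}}{27^{\,n-k}} .
\end{equation}
In view of~\eqref{gradphi}, the sets~$\Omega\setminus N_k$ contribute~$O(\eta^2)$ to the sum in~\eqref{leak}.

$\bullet$ In~$N_k$, by~\eqref{vanish}, we need only consider the fields~$g_m$ such that~$\ell_k\le10s_m$. The set~$\cS_m$ lies on~$O(\ell_m^{-1})$ lines, so the part of the support of~$g_m$ contained in~$\Omega$ is covered by~$O(\ell_m^{-1}s_m^{-1})$ discs of radius~$s_m$. By~\eqref{mass}, the integral of~$|W_{k,\nu}(t)|$ over each disc is~$O(\ell_ks_m^2)$. Hence
\[
\int_\Omega|W_{k,\nu}(t)|\,|g_m|\,dx\lesssim\frac{\ell_k}{\ell_m}\quad\hbox{if}\quad\ell_k\le10s_m .
\]
The sum over these values of~$k$ is~$O(s_m/\ell_m)$, and the sum over~$m$ is then~$O(\eta)$ by~\eqref{radii}. This proves~\eqref{leak}.

The constant in~\eqref{leak} is universal and~$I$ has length~$30$. We can therefore fix~$\eta$, once and for all, so that
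\begin{equation}\label{leak2}
\sum_{k=0}^n\int_I\int_\Omega|W_{k,\nu}|\,|\nabla\varphi_\nu|\,dx\,dt\le\frac12 .
\end{equation}

\subsubsection{The fine generations and the slow region}
Let~$k\ge1$. As~$W_k$ is supported in~$\Omega'$, Inequality~\eqref{mass} gives
\[
\|W_{k,\nu}(t)\|_{L^1}\le\|W_k\|_{L^1}\lesssim\ell_k\quad\hbox{and}\quad\|W_{k,\nu}(t)\|_{L^\infty}\lesssim\ell_k\Big(1+\frac{\ell_k}{\sqrt{\nu t}}\Big).
\]
Multiplying these bounds and integrating in time, we find
\begin{equation}\label{L2}
\|W_{k,\nu}\|_{L^2(I\times\R^2)}\lesssim\ell_k\Big(1+\frac{\ell_k}{\sqrt\nu}\Big)^{\frac12}.
\end{equation}
The field~$V-W$ is bounded and vanishes in~$B(0,3L)$, so~$|e^{\nu t\Delta}(V-W)|\le M\nu$ in~$I\times\Omega$. Consequently the field~$H_\nu\eqdef V_\nu-\sum_{k\le n}W_{k,\nu}$ satisfies
\[
\|H_\nu\|_{L^2(I\times\Omega)}\le M\ell_n .
\]
By~\eqref{radii} and the Cauchy--Schwarz inequality,
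\[
\int_I\int_\Omega|H_\nu|\,|g_m|\,dx\,dt\le M\,\frac{(n-m+1)^2}{3^{\,n-m}} .
\]
We may thus fix an integer~$J\geq1$, independent of~$\nu$, such that
\begin{equation}\label{leak3}
\sum_{m\le n-J}\int_I\int_\Omega|H_\nu|\,|g_m|\,dx\,dt\le\frac12 .
\end{equation}
We take~$\nu$ so small that~$n\ge J$.

Let~$\zeta\in C_c^\infty(]-1,2[^2)$ take values in~$[0,1]$ and be equal to~$1$ on~$[-\frac12,\frac32]^2$. We define
\[
\zeta_\nu(x)\eqdef\zeta(x)\prod_{k=0}^{n-J}\min\Big\{1,\Big(\frac{\dist(x,\cS_k)}{s_k}-1\Big)_+\Big\}.
\]
As in~\eqref{gradphi}, we have~$\|\nabla\zeta_\nu\|_{L^\infty}\le M/\ell_n$. On the support of~$\zeta_\nu$, the generations~$k\le n-J$ are estimated by~\eqref{tail}, and the generations~$k>n-J$ by~\eqref{L2}. This gives~$\|\zeta_\nu V_\nu\|_{L^2(I\times\Omega)}\le M\ell_n$, and completes the proof of assertions~(1) and~(2).

It remains to treat the fields~$g_m$ with~$n-J<m\le n$. For these indices~$m\ge1$, so~$g_m$ is supported where~$\zeta=1$. By~\eqref{vanish} it vanishes in~$N_k$ for all~$k\le n-J$. Hence~$\zeta_\nu=1$ at almost every point where~$g_m\ne0$, and~$|g_m|\le M\zeta_\nu/\ell_n$. For~$0\le f\le1$ we deduce that
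\begin{align*}
\sum_{n-J<m\le n}\int_I\int_\Omega f\,|H_\nu|\,|g_m|\,dx\,dt&\le\frac M{\ell_n}\,\|H_\nu\|_{L^2(I\times\Omega)}\,\|f\zeta_\nu\|_{L^2(I\times\Omega)}\\
&\le M\Big(\int_I\int_\Omega f\,\zeta_\nu\,dx\,dt\Big)^{\frac12}.
\end{align*}
Adding~\eqref{leak2} and~\eqref{leak3} to this inequality gives assertion~(3). Lemma~\ref{test} is proved. \qed

\end{document}
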